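\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bF}{{\mathbf F}}

\begin{document}

\title{Groups with prescribed quadratic-non-quadratic\\ Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every non-decreasing function $f(n)\ge n^2$ computable in time $O(\sqrt{f(n)})$ is equivalent to the Dehn function of a finitely presented group. In particular, one can prescribe the places and the heights of the non-quadratic jumps of a Dehn function, and keep it quadratic wherever monotonicity permits.
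\end{abstract}

\section{Introduction}

Fix a finite presentation of a group $G$. The {\em area} of a word trivial in $G$ is the least number of cells in a van Kampen diagram for it. The {\em Dehn function} $\delta(n)$ is the largest area of such a word of length at most $n$. We write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn+C$ for a constant $C$, and call $f$ and $g$ {\em equivalent} if $f\preceq g\preceq f$. Up to equivalence, $\delta$ depends on $G$ only.

A Dehn function is either linear or at least quadratic \cite{Gr1}, \cite{O1}, \cite{Bo}. Ol'shanskii \cite{O2} found a Dehn function which is quadratic on arbitrarily long intervals and reaches $n^2\log n/\log\log n$ along a doubly exponential sequence. His group has two non-homeomorphic asymptotic cones \cite{OS}. Later he showed \cite{O3} that a Dehn function which is quadratic on an infinite set can be exponential on another one, and can even fail to have a recursive upper bound. These theorems give estimates on special sets of integers.

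The theorems which realize a given function $f$ as a Dehn function exclude such behavior. Sapir, Birget and Rips \cite{SBR} require $f$ to be superadditive, at least $n^4$, and computable in time $O(\sqrt[4]{f(n)})$ (more generally, to be a superadditive fourth power of a time function). Ol'shanskii \cite{O4} reaches the exponent $2$, for a class of polynomially bounded functions with non-decreasing ratio $f(n)/n^2$.

We show that, above $n^2$, no condition on the shape of $f$ is needed except monotonicity.

\begin{theorem}\label{th1}
Let $f\colon{\mathbb N}\to{\mathbb N}$ be a non-decreasing function with $f(n)\ge n^2$, whose binary expansion is computable by a multi-tape Turing machine in time $O(\sqrt{f(n)})$. Then $f$ is equivalent to the Dehn function of a finitely presented group.
\end{theorem}

\begin{cy}\label{cy1}
Let $\Psi$ satisfy the hypotheses of Theorem \ref{th1}. Let $n_1<n_2<\dots$ be powers of $2$ such that membership of $n$ in this sequence is decidable in time $O(n)$. Then there is a finitely presented group whose Dehn function $\delta$ is equivalent to
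$$\max\bigl(n^2,\ \max_{n_i\le n}\Psi(n_i)\bigr).$$
In particular, for some constant $C$ and all large $i$:

(1) $n^2\preceq\delta\preceq\Psi$;

(2) $\delta(Cn_i)\ge\Psi(n_i)/C$;

(3) $\delta(x)\le Cx^2$ whenever $\sqrt{\Psi(n_i)}\le x\le n_{i+1}/C$.
\end{cy}

If $\Psi(n)/n^2\to\infty$, then, up to constant factors, no non-decreasing function with property (2) is quadratic on a larger set than in (3). Taking $n_i=2^{2^i}$ and $\Psi(n)$ of order $n^2\log n/\log\log n$, we recover the estimates of \cite{O2}. Now the exceptional intervals have multiplicative length only $O(\sqrt{\log n_i/\log\log n_i})$. Our groups, unlike that of \cite{O2}, are not HNN extensions of free groups.

For sparse $(n_i)$ and $\Psi(n)/n^2\to\infty$, these Dehn functions are not equivalent to superadditive ones, contrary to the conjecture stated in \cite{GS}, \cite{SBR}. Indeed, (2) and superadditivity would give a value of order at least $x^3/n_i$ at $x=\sqrt{\Psi(n_i)}$.

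Theorem \ref{th1} follows from a statement that covers non-recursive functions as well. Let $\cN$ be a non-deterministic multi-tape Turing machine whose inputs are positive integers written in unary. Let $L$ be the set it accepts, and let $T(m)$ be the least time in which $m\in L$ is accepted. We assume that $\cN$ reads its input, so that $T(m)\ge m$.

\begin{theorem}\label{th2}
For every such machine $\cN$ there is a finitely presented group $G$ whose Dehn function is equivalent to
$$n^2+\sum_{m\in L,\ m\le n}T(m)^2.$$
\end{theorem}

This gives the following extension of the main theorem of \cite{O3}.

\begin{cy}\label{cy2}
For every recursively enumerable Turing degree and every recursive function $g$, there is a finitely presented group whose word problem has this degree and whose Dehn function is at most $Cx^2$, with one constant $C$, on infinitely many intervals $m\le x\le g(m)$.
\end{cy}

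Some bound on the time of computation is necessary in Theorem \ref{th1}, even for $f(n)=n^\alpha$ \cite{SBR}. We do not know whether our bound is the best one, and we do not obtain a description of all Dehn functions.

The group $G$ is made of two parts. The first is a variant $E$ of Abels' solvable group \cite{Ab}. It has central involutions $z_m$ of length about $m$. Cornulier and Tessera \cite{CT} proved that Abels' group over ${\mathbb F}_p[t,t\iv,(t-1)\iv]$ has quadratic Dehn function, and used its central quotients to produce finitely generated groups with non-homeomorphic asymptotic cones. Section 3 adapts their proof.

The second part is a machine $\cM$, defined in Section 4, which checks an equation obtained from $\cN$ in Section 2. It is a version of Sapir's $S$-machine \cite{SBR}, with locked sectors and history tapes as in \cite{O3}, \cite{O4}. The rules of $\cM$ act on $E$, and we set the hub equal to a central element $w$ of $E$ instead of $1$. A closed computation verifying that $m\in L$ commutes with the hub, but it moves $w$ to $wz_m$. So $z_m$ is killed at the price $T(m)^2$. Since $z_m$ is a central involution, no word has to pay this price twice.

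Everything else must cost only $O(n^2)$. This is proved in Sections 5 and 6. The hub is a Coxeter relation, which lets us reduce the estimate to geodesic triangles. The lower bound is obtained in Section 7.

Throughout, $|\cdot|$ denotes word length, and the {\em cost} of an equality $u=v$ is the area of $uv\iv$. The constants in $O(\cdot)$ and $\asymp$ depend only on the machine and the presentations. We shall use Gromov's {\em halving argument} \cite{Gr2}, \cite{CT}. Divide a trivial word $u$ into halves, quarters, and so on. For every subword $v$ that appears, choose an equal word $\hat v$ of length $O(|v|)$, with $\hat u$ empty. If the triangle $\hat v_1\hat v_2\hat v\iv$ has area $O(|v|^2)$ for every division $v=v_1v_2$, then $u$ has area $O(\sum_j2^j(|u|/2^j)^2)=O(|u|^2)$.

\section{An equation simulating the machine $\cN$}

\begin{lemma}\label{eq}
There exist
\begin{itemize}
\item a finitely generated group $\Lambda$ acting on finitely many trees so that the $1$-skeleton of their product is its Cayley graph, and an element $c\ne1$ of $\Lambda$,
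\item a free group $\Phi=\Phi_1*\dots*\Phi_4$ with finite basis $X=X_1\sqcup\dots\sqcup X_4$, where $\Phi_j=\la X_j\ra$, and homomorphisms $\phi\colon\Phi\to\Lambda$, $\nu\colon\Phi\to{\mathbb Z}$,
\end{itemize}
such that the set $\cV=\{u\in\Phi_1\Phi_2\Phi_3\Phi_4:\phi(u)=c\}$ satisfies $\nu(\cV)=L$ and
$$\min\{|u|:u\in\cV,\ \nu(u)=m\}\asymp T(m)\qquad(m\in L).$$
\end{lemma}

\begin{proof}
{\bf Step 1.} Replace every tape of $\cN$ by two stacks. Let the machine first guess and count its input, and finally empty its stacks. We obtain a finite directed graph with two distinguished vertices $s_0,s_1$. Each edge carries one instruction: push a letter on a stack, pop a given letter from a stack, count, or do nothing. A {\em run} is a path from $s_0$ to $s_1$ which can be executed starting and ending with empty stacks. Runs with $m$ counting edges exist exactly when $m\in L$, and the shortest one has length $\asymp T(m)$.

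We replace the stacks by free groups, using a form of the padding from \cite{Ka}. For each stack take the free group on its alphabet and an extra letter $\#$. Let $\Lambda_*$ be the direct product of these groups. Label an edge pushing $\alpha$ by $\#\alpha$. Subdivide an edge popping $\alpha$ into two edges labeled $1$ and $\alpha\iv$, and attach a loop labeled $\#\iv$ at the middle vertex. Add a path $s_1\to s_2\to s_\infty$, with one loop $\#\iv$ at $s_2$ for every stack. All remaining edges get the label $1$. No edge leaves $s_\infty$.

A run gives a path from $s_0$ to $s_\infty$ with trivial label: remove the trailing letters $\#$ before each pop and at the end. Each $\#$ is removed once, so the length grows by a bounded factor.

Conversely, take a path from $s_0$ to $s_\infty$ with trivial label. For a fixed stack the label is a product of blocks $\#\alpha$ and $\#^{-j}\alpha\iv$, followed by some $\#^{-j}$ ($j\ge0$). Fix a non-crossing pairing of its letters given by free cancellation. Suppose that some $\alpha\iv$ is paired with a later $\alpha$, and take the closest such pair. The letter $\#$ preceding this $\alpha$ is paired with an earlier $\#\iv$ lying inside the pair. That $\#\iv$ belongs to a block $\#^{-j}\beta\iv$. Then $\beta\iv$ and its partner both lie between the paired letters $\#\iv$ and $\#$, and the partner must come after $\beta\iv$. This contradicts our choice. So every pop is paired with an earlier push of the same letter, without crossings, and the path comes from a run which is not longer than the path.

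{\bf Step 2.} We need a way to recognize positive words. After adding loops at an isolated vertex, we may assume that the number of edges is an odd prime $r$. Call the edges $a_x$, $x\in{\mathbb F}_r$, and put
$$\Lambda_0=\la a_x,b_y\ (x,y\in{\mathbb F}_r)\mid b_ya_x=a_{x+y}b_{x-y}\ra .$$
(Relations of this kind define the bireversible automata of \cite{BDR}, \cite{SS}.) Any two of $x,y,x+y,x-y$ determine the other two. Hence the link of the presentation complex is a complete bipartite graph, and its universal cover is the product of an $a$-tree and a $b$-tree \cite{Wi}. In particular, every element of $\Lambda_0$ is uniquely the product of a reduced $a$-word and a reduced $b$-word. Consider the equation
\begin{equation}\label{pos}
u_1v=v'a_0^k,
\end{equation}
where $u_1$ is a reduced $a$-word and $v,v'$ are $b$-words. Moving a $b$-letter across an $a$-letter preserves their exponents. So (\ref{pos}) implies that $u_1$ has $|k|$ letters, all with exponents of the same sign as $k$.

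Conversely, every positive word $u_1$ of length $k$ satisfies (\ref{pos}) with $|v|=|v'|=k$. To see this, encode $a_{x_0}\dots a_{x_{k-1}}$ by $Z=\sum x_it^i\in{\mathbb F}_r[t]/(t^k)$. Moving $b_y$ across this word replaces $Z$ by $QZ+y/(1+t)$, where $Q=(1+2t)/(1+t)=1+t+\dots$. Starting from $Z=0$, in $k$ moves we obtain any element $(1+t)\iv\sum_{i<k}y_iQ^i$. These exhaust the ring, because $(Q-1)^i=t^i+\dots$.

{\bf Step 3.} Let $\Lambda_\star$ be the free group on the vertices of our graph and a letter $\star$. For an edge $a$ from $s$ to $s'$ put $\sigma(a)=s\iv\star s'$. A non-empty positive $a$-word is mapped by $\sigma$ to $s\iv\star^ks'$ exactly when it is a path of length $k$ from $s$ to $s'$.

Set $\Lambda=\Lambda_0\times\Lambda_\star\times\Lambda_*$ and $c=(1,s_0\iv s_\infty,1)$. Let $X_1=\{a_x\}$ and $X_3=\{\xi\}$, and let $X_2,X_4$ be two copies of $\{b_y\}$. Define
$$\phi(a)=(a,\sigma(a),\mathrm{label}(a)),\quad\phi(b)=(b,1,1),\quad\phi(\xi)=(a_0\iv,s_\infty\iv\star\iv s_\infty,1).$$
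Let $\nu$ be $1$ on the counting edges and $0$ on the other letters. A word $u_1v\xi^kv'^{-1}\in\Phi_1\Phi_2\Phi_3\Phi_4$ belongs to $\cV$ exactly when (\ref{pos}) holds, $\sigma(u_1)=s_0\iv\star^ks_\infty$, and the label of $u_1$ is trivial. Here $k\ne0$ since $s_0\ne s_\infty$. If $k$ were negative, then $u_1\iv$ would be a path leaving $s_\infty$. So $u_1$ is a path from $s_0$ to $s_\infty$ with trivial label. Conversely, every such path of length $k$ extends to a word of length $4k$ in $\cV$. The lemma now follows from Step 1.
\end{proof}

\section{The auxiliary group $E$}

Let $R={\mathbb F}_2[t,t\iv,(t+1)\iv]$. Let $K=K_0\times K_1\times K_\infty$ be the product of the completions of ${\mathbb F}_2(t)$ at the places $0,1,\infty$. For an element of $K$, a vector or a matrix, $\|\cdot\|$ denotes the largest absolute value of a component. Put $\cO=\{a\in K:\|a\|\le1\}$. Then $K=R+\cO$ by partial fractions, and $R\cap\cO={\mathbb F}_2$.

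Let $U$ be the group of block upper unitriangular $5\times5$ matrices with four diagonal blocks, of sizes $2,1,1,1$. We denote its elementary matrices by $x_{ij}(a)$, $1\le i<j\le4$, where $a$ is a column of height $2$ if $i=1$. Put
$$D=\{\mathrm{diag}(I,d_2,d_3,1):d_2,d_3\in R^\times\}\cong{\mathbb Z}^4,\qquad E=U(R)D.$$
The subgroup $W=x_{14}(R^2)$ is central in $E$, and we identify it with the additive group $R^2$. The group $GL_2(R)$, placed in the first block, acts on $E$ by conjugation. It fixes $D$ and acts naturally on $W$. For $\omega\in W$ put $\ell(\omega)=\log_2(2+\|\omega\|)$.

\begin{lemma}\label{abels}
Let $\bF$ be a finitely generated free group with a homomorphism to $GL_2(R)$. Then $A=E\rtimes\bF$ is finitely presented and has at most quadratic Dehn function. For $\omega\in W$ we have $1+|\omega|_A\asymp\ell(\omega)$.
\end{lemma}

\begin{proof}
We follow the method of \cite{CT}. Put $P=D\times\bF$. Then $A$ is a cocompact lattice in $\widehat A=U(K)\rtimes P$. Compact presentability and the Dehn function are quasi-isometry invariants of compactly generated locally compact groups (see \cite[Section 2]{CT}). So we work in $\widehat A$. As letters we take all elements of $U(\cO)$ and a finite generating set of $P$. As relators we take all trivial words of length below a large constant.

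A {\em root subgroup} is one of the groups $U_{ij}^v$ of matrices $x_{ij}(a)$ with $a$ over $K_v$, where $ij\ne14$. An element of $D$ multiplies $\|a\|$ by $|d_i/d_j|_v$, where $d_1=d_4=1$. The logarithms of these factors are non-zero linear forms on ${\mathbb Z}^4$. The three valuations are pairwise non-proportional on $R^\times$. Hence two of these forms are negatively proportional only for the pairs $(U_{12}^v,U_{24}^v)$ and $(U_{13}^v,U_{34}^v)$, which we call {\em opposite}. Any two non-opposite root subgroups, together with their commutator subgroup, are contracted by a common element of $D$.

For each root subgroup fix $\kappa\in D$ contracting it. Represent its element $x=x_{ij}(a)$ by the word $\tilde x=\kappa^{-k}x_0\kappa^k$, with $x_0\in U(\cO)$ and $k\ge0$ minimal. Its length is $O(\log(2+\|a\|))$. An element of $\widehat A$ of length at most $n$ has the form $ug$ with $u\in U(K)$, $g\in P$, $|g|\le n$ and $\|u\|\le2^{O(n)}$. Since $x_{14}(a)=[x_{12}(a),x_{24}(1)]$, every $u$ is a product of a bounded number of root elements, of norms polynomial in $\|u\|$. This gives a normal form $\tilde x_1\dots\tilde x_kg$ of length $O(n)$ with bounded $k$. It also shows that our letters generate $\widehat A$, and proves the assertion about $|\omega|_A$.

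Consider a trivial word of length $O(n)$ whose letters come from $P$ and from root subgroups contracted by one fixed $\kappa\in D$. We claim that its area is $O(n^2)$. Conjugation by $\kappa$ costs $O(n)$ and keeps the $P$-letters. After $O(n)$ such conjugations the root letters are so close to $1$ that they remain in $U(\cO)$ while we move them to the left past the $P$-letters. These moves cost $O(n^2)$. The root letters then multiply to $1$ inside $U(\cO)$ at cost $O(n)$. What is left is a trivial word in $P$, of area $O(n^2)$.

Thus, for root elements of norm $2^{O(n)}$, the following relations cost $O(n^2)$: conjugation by a $P$-word of length $O(n)$, the addition law in a root subgroup, and the commutator formula for two non-opposite root subgroups.

We deduce the remaining elementary relations of $U$ from a bounded number of these. Different places commute, so fix $v$. With $[x,y]=xyx\iv y\iv$, put
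$$\gamma(a,b)=[x_{12}(a),x_{24}(b)],\qquad\gamma'(a,b)=[x_{13}(a),x_{34}(b)].$$
Let $x=x_{12}(a)$, $y=x_{23}(b)$, $s=x_{34}(b')$ and $r=x_{13}(ab)$. The element $[y,s]=x_{24}(bb')$ commutes with $r$ and $s$, and
$$x[y,s]x\iv=[ry,s]=r[y,s]r\iv[r,s]=[r,s][y,s].$$
So $\gamma(a,bb')=\gamma'(ab,b')$. Taking $b=1$ and then $b'=1$, we see that both $\gamma(a,b)$ and $\gamma'(a,b)$ equal $x_{14}(ab)$, where $x_{14}(a)$ now stands for the word $\gamma(a,1)$. The word $\gamma$ commutes with $U_{13}^v$ and $U_{34}^v$, and $\gamma'$ commutes with $U_{12}^v$ and $U_{24}^v$. Conjugation by $U_{23}^v$ multiplies the first argument of the commutator $\gamma$ by an element of $U_{13}^v$, which commutes with both arguments. Hence $x_{14}(a)$ is central, and therefore it is additive in $a$.

Now take a triangle of three normal forms, of perimeter $O(n)$. Move its $P$-parts to the right and cancel them. Then collect the boundedly many root elements. This uses boundedly many of the above relations, with norms $2^{O(n)}$, and so it costs $O(n^2)$. The halving argument completes the proof.
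\end{proof}

\section{The machine $\cM$ and the group $G$}

The machine $\cM$ has three tapes. Their contents are elements of the groups $\Lambda_1=\Phi$, $\Lambda_2=\Lambda$, $\Lambda_3=\Phi$, regarded as disjoint copies. So a {\em configuration} is a triple $(g_1,g_2,g_3)$. The set of rules is $\Theta=\{x',x'':x\in X\}\cup\{\tau\}$. A rule $\theta$ is given by subgroups $\Lambda_i(\theta)\le\Lambda_i$ and elements $\psi_i(\theta)\in\Lambda_i(\theta)$:
$$\begin{array}{c|ccc|ccc}
\theta&\Lambda_1(\theta)&\Lambda_2(\theta)&\Lambda_3(\theta)&\psi_1(\theta)&\psi_2(\theta)&\psi_3(\theta)\\ \hline
x'&\Phi&1&1&x&1&1\\
x''\ (x\in X_j)&\Phi&\Lambda&\Phi_1*\dots*\Phi_j&x&\phi(x)&x\\
\tau&1&1&\Phi&1&1&1
\end{array}$$
The rule $\theta^{\pm1}$ is applicable to tape $i$ if $g_i\in\Lambda_i(\theta)$, with one exception: $\tau^{\pm1}$ is applicable to tape $2$ exactly when $g_2=c$. The application replaces $g_i$ by $g_i\psi_i(\theta)^{\pm1}$. A rule is applicable to a configuration if it is applicable to all three tapes. We say that $\theta$ {\em locks} tape $i$ if $\Lambda_i(\theta)=1$.

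{\em Histories} are reduced words in the free group $F=F'*F''*\la\tau\ra$ on $\Theta$. Here $F'$ and $F''$ consist of the copies $u'$ and $u''$ of the words $u\in\Phi$.

\medskip

{\em Comment.} The rules $x'$ write a word $u\iv$ on tape $1$. The rules $x''$ erase it, evaluate $\phi(u)$ on tape $2$, and record $u$ on tape $3$. The rule $\tau$ changes nothing, but it can be applied only if $u\in\cV$.

\medskip

Let $\cR$ be the graph whose vertices are the configurations reachable from $(1,1,1)$, with an edge for every application of a rule from $\Theta$. Let $\Omega\le F$ be the group of histories of the closed paths at $(1,1,1)$.

\begin{lemma}\label{reach}
The reachable configurations are the triples $(a,\phi(b),b)$ with $a\in\Phi$ and $b\in\Phi_1\Phi_2\Phi_3\Phi_4$. Such a triple is reached in at most $|a|+2|b|$ steps. The graph $\cR$ is a tree with a $\tau$-loop attached at each vertex $(1,c,u)$, $u\in\cV$. Hence $\Omega$ is generated by the words
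$$h_u=(u')\iv u''\,\tau\,(u'')\iv u',\qquad u\in\cV.$$
\end{lemma}

\begin{proof}
The rules preserve this set of triples, and the history $(ab\iv)'b''$ leads to $(a,\phi(b),b)$. Use the coordinates $ab\iv$ and $b$. An $x'$-edge exists only where $b=1$, and it multiplies the first coordinate by $x$. An $x''$-edge keeps the first coordinate and multiplies the second one by $x$. So these edges form a tree.
\end{proof}

We now turn $\cM$ into a group. Let $S_i$ be the multiple HNN extension of $\Lambda_i$ with stable letters $\lambda_i(\theta)$, $\theta\in\Theta$, where $\lambda_i(\theta)$ commutes with the generators of $\Lambda_i(\theta)$. We add to its presentation the generators
$$\rho_i(\theta)=\lambda_i(\theta)\psi_i(\theta),\qquad\mbox{except that}\quad\rho_2(\tau)=c\iv\lambda_2(\tau)c.$$
The generators $\lambda_i(\theta)$ and $\rho_i(\theta)$ are called {\em $\theta$-letters}. They define embeddings $\lambda_i,\rho_i\colon F\to S_i$. By Britton's lemma, a history $h$ is applicable to the content $g$ of tape $i$ exactly when $\lambda_i(h)\iv g\rho_i(h)\in\Lambda_i$, and then this element is the resulting content.

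The groups $S_1$ and $S_3$ are right-angled Artin groups, and $S_2$ is the free product of $\Lambda\times F''$ and a free group. So $B=S_1*S_2*S_3$ is a CAT(0) group, and its Dehn function is at most quadratic \cite{BH}. Each $\Lambda_i$ is a retract of $B$, and hence it is undistorted.

Let $S$ be the HNN extension of $B$ with stable letters $q_1,q_2$ and relations
\begin{equation}\label{rel1}
\rho_1(\theta)q_1=q_1\lambda_2(\theta),\qquad\rho_2(\theta)q_2=q_2\rho_3(\theta)\qquad(\theta\in\Theta).
\end{equation}
Let $M_0$ be obtained from $S$ by adding generators $q_0,q_3$ and relations
\begin{equation}\label{rel2}
q_0^2=q_3^2=1,\qquad\lambda_1(\theta)q_0=q_0\lambda_1(\theta),\qquad\lambda_3(\theta)q_3=q_3\lambda_3(\theta).
\end{equation}
We identify the letters $q_0\iv,q_3\iv$ with $q_0,q_3$. Put
$$p=q_1q_2,\qquad H=(q_0\,pq_3p\iv)^5,\qquad M=M_0/\la\la H\ra\ra.$$
The word $H$ is the {\em hub}. There is a homomorphism $\pi\colon M\to F$ sending each $\theta$-letter to its rule and all other generators to $1$. It does not increase lengths.

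Let $F$ act on $E$ through the following homomorphism to $GL_2(R)$:
$$x'\mapsto I,\qquad x''\mapsto\begin{pmatrix}1&0\\0&t^{-\nu(x)}\end{pmatrix},\qquad\tau\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
The groups $M_0$ and $M$ act on $E$ through $\pi$. Consider the elements $w=\binom01$ and $z_m=\binom{t^m}0$ of $W$. Every $z_m$ is fixed by $F$, and
\begin{equation}\label{move}
h_u\cdot w=w+z_{\nu(u)}\qquad(u\in\cV).
\end{equation}
For a finite set $J$ we write $z_J=\sum_{m\in J}z_m$. Finally we define
$$G=(E\rtimes M_0)/\la\la Hw\ra\ra .$$

Let $\bF$ be the free group on the generators of $M_0$, and let $A=E\rtimes\bF$. Generate $A$ by the basis of $\bF$ and finitely many {\em $E$-letters}, which are elements of $E$ and include $w$. By Lemma \ref{abels}, $G$ has a finite presentation consisting of the relators of $A$, the relators of $M_0$, and $Hw$. Deleting the $E$-letters defines a homomorphism $G\to M$.

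Put $e_i(h)=\lambda_i(h)\iv\rho_i(h)$. The relations (\ref{rel1}) give, at cost $O(|h|)$,
\begin{equation}\label{conf}
\lambda_1(h)\iv p\,\lambda_3(h)=e_1(h)\,q_1\,e_2(h)\,q_2\,e_3(h)\iv .
\end{equation}
There is a retraction $S\to S_i$ which kills $q_1$, $q_2$ and the other two tape groups, and identifies the other $\theta$-letters with those of $S_i$ according to (\ref{rel1}). It does not increase lengths, and it sends the element (\ref{conf}) to $e_i(h)^{\pm1}$. Therefore
\begin{equation}\label{ret}
|e_i(h)|_{S_i}\le|\lambda_1(h)\iv p\,\lambda_3(h)|_S,\qquad\Omega=\{h:\lambda_1(h)p=p\lambda_3(h)\}.
\end{equation}

\begin{lemma}\label{kill}
For a finite set $J\subseteq L$, a shortest word representing $z_J$ in $A$ is trivial in $G$ and has area $O(\sum_{m\in J}T(m)^2)$.
\end{lemma}

\begin{proof}
Let $m\in L$. Choose $u\in\cV$ with $\nu(u)=m$ and $|u|=O(T(m))$. The words $e_i(h_u)$ are trivial in $B$. So by (\ref{conf}), $\lambda_1(h_u)p=p\lambda_3(h_u)$ at cost $O(T(m)^2)$. Hence $\lambda_1(h_u)$ commutes with $H$, and so with $w$, at cost $O(T(m)^2)$. By (\ref{move}), the word $[\lambda_1(h_u),w]$ represents $z_m$ in $A$.

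Now let $m=\max J$. Both $z_J$ and $z_{J\setminus\{m\}}$ have length $O(m)$ in $A$, and $m\le T(m)$. So by Lemma \ref{abels} we can pass from the first to the second at cost $O(T(m)^2)$. The lemma follows by induction.
\end{proof}

\section{Computations of $\cM$ with arbitrary bases}

The {\em $q$-letters} are $q_0,q_1^{\pm1},q_2^{\pm1},q_3$. For a $q$-letter $y$, write the relations (\ref{rel1}), (\ref{rel2}) as $l_y(\theta)y=yr_y(\theta)$. Each of the six maps $\lambda_i,\rho_i$ equals $r_y$ for exactly one $y$.

A {\em sector of type $i$} is a word $ygy'$ such that $r_y,l_{y'}\in\{\lambda_i,\rho_i\}$, $g\in\Lambda_i$, and $g\ne1$ if $y'=y\iv$. A rule $\theta$ is applicable to it if $r_y(\theta)\iv g\,l_{y'}(\theta)\in\Lambda_i$, and then $g$ is replaced by this element. By Britton's lemma there are two possibilities.
\begin{itemize}
\item The sector is {\em unfolded}, that is, $y'\ne y\iv$. Its {\em content} is $g$ if $r_y=\lambda_i$, and $g\iv$ otherwise. The rules treat this content exactly as they treat tape $i$.
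\item The sector is {\em folded}, that is, $y'=y\iv$. Its content is $g$. No rule locking tape $i$ is applicable. If $r_y=\lambda_i$, the content never changes. If $r_y=\rho_i$, the rule $\theta$ conjugates it by $\psi_i(\theta)$.
\end{itemize}
A word $y_0g_1y_1\dots g_ky_k$ is {\em admissible} if all its subwords $y_{j-1}g_jy_j$ are sectors. Its {\em base} is $y_0\dots y_k$. A {\em computation} applies the letters of a history to all sectors simultaneously.

\begin{lemma}\label{width}
Consider a computation with at least five sectors, in which all initial and all final contents have length at most $d$, where $d\ge1$. Then at least one of the following holds.

(a) All sectors are unfolded. At every moment the sectors of type $i$ have a common content $g_i$, and the configuration $(g_1,g_2,g_3)$ is reachable.

(b) The content of every sector, except possibly the first two and the last two, has length $O(d)$ throughout the computation.
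\end{lemma}

\begin{proof}
Let $h$ be the history. Suppose first that $h$ contains both a letter of $F'$ and $\tau^{\pm1}$. Then every tape is locked at some moment, so all sectors are unfolded. Sectors of the same type have equal contents at that moment, and hence always. When a letter of $F'$ is applied, the configuration has the form $(a,1,1)$, which is reachable. So (a) holds.

In the remaining cases we prove (b). Fix a sector $\Sigma$ which is not among the first two or the last two. We may assume that it is not a folded sector with $r_y=\lambda_i$. We shall use the convexity of the distance between two points moving with constant speeds along geodesics of a tree. If $v_s$ is the prefix of length $s$ of a reduced word $v\in\Phi$, it shows that $|gv_s|$ and $|v_s\iv gv_s|$ are convex functions of $s$.

{\bf Case 1}: $h\notin F''$. Then tape $2$ is locked at some moment, so all sectors of type $2$ are unfolded. The sector $\Sigma$ either has type $2$ or is adjacent to a sector of type $2$. Hence sectors of types $1$ and $3$ are both present.

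Suppose that $h$ contains letters of $F'$ but not $\tau^{\pm1}$. A sector of type $3$ is then unfolded, and its content is trivial whenever a letter of $F'$ is applied. A subword $v''$ of $h$ multiplies this content by $v$. So $h=a''v'b''$ with $a,v,b\in\Phi$ and $|a|,|b|\le d$. The content of $\Sigma$ has length $O(d)$ during $a''$ and $b''$. During $v'$ its length is constant or convex, and (b) follows.

If $h$ contains $\tau^{\pm1}$ but no letters of $F'$, then a sector of type $1$ shows in the same way that $h=a''\tau^kb''$ with $|a|,|b|\le d$. The rule $\tau$ changes no contents, and (b) follows again.

{\bf Case 2}: $h=v''$ with $v\in\Phi$. If $\Sigma$ has type $1$ or $3$, convexity applies. Let $\Sigma$ have type $2$ and initial content $g$. Its content at time $s$ is $g\phi(v_s)$ or $\phi(v_s)\iv g\phi(v_s)$. It shares a letter $q_2^{\pm1}$ with a sector of type $3$. If that sector is unfolded, then $|v|\le2d$ and we are done.

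Otherwise its initial content $b\ne1$ satisfies $|b|,|v\iv bv|\le d$. So both ends of the geodesic $[1,v]$ in the Cayley tree of $\Phi$ lie within $d/2$ of the axis of $b$, and hence so does the whole geodesic. Projecting to the axis, we find a monotone sequence of integers $k(s)$, with $k(0)=0$, such that $|b^{-k(s)}v_s|\le2d$. Put $\beta=\phi(b)$. Up to an error $O(d)$, the length of the content of $\Sigma$ at time $s$ is $|g\beta^k|$ or $|\beta^{-k}g\beta^k|$ with $k=k(s)$.

In each of the trees on which $\Lambda$ acts, $\beta$ moves the base point $o$ by $O(d)$. So $o$ lies within $O(d)$ of a fixed point of $\beta$ or of its axis, and $\beta^ko$ stays within $O(d)$ of a point moving with constant speed along a geodesic. Length in $\Lambda$ is the sum of the displacements of $o$ in these trees. Hence both $|g\beta^k|$ and $|\beta^{-k}g\beta^k|$ differ by $O(d)$ from convex functions of $k$. The relevant one is $O(d)$ at $k(0)$ and at $k(|v|)$, and so it is $O(d)$ between them.
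\end{proof}

The next lemma will allow us to place hubs close to the boundary of a diagram.

\begin{lemma}\label{near}
If $s\in\lambda_1(F)\,p\,\lambda_3(F)$, then $s=\lambda_1(a)\,p\,\lambda_3(b)$ for some $a,b\in F$ with $|a|+|b|=O(|s|_S)$.
\end{lemma}

\begin{proof}
Put $n=|s|_S$. Write $s=\lambda_1(hf)\iv p\,\lambda_3(hf_*)$, where $h$ is the longest common prefix of the two reduced words involved. Then $|f|+|f_*|=|\pi(s)|\le n$, and so $|e_i(h)|\le2n$ by (\ref{ret}).

Write $h=h_0h_1$, where $h_0$ is the longest prefix applicable to $(1,1,1)$, and let $(g_1,g_2,g_3)$ be the result of applying $h_0$. Then $e_i(h)=\lambda_i(h_1)\iv g_i\rho_i(h_1)$. If $h_1$ is non-empty, its first letter is not applicable to some tape $i$. For this $i$ the expression is reduced in the HNN extension $S_i$, whence $|h_1|\le n$. So all $g_i$ have length $O(n)$. By Lemma \ref{reach}, the same configuration is reached by a history of length $O(n)$. By (\ref{conf}), we can substitute this history for $h_0$ without changing $s$.
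\end{proof}

\section{Upper bounds for areas of diagrams}

Consider the bipartite graph with vertex set $S/\lambda_1(F)\sqcup S/\lambda_3(F)$, in which $s\lambda_1(F)$ is adjacent to $sp\lambda_3(F)$ for every $s\in S$. Let ${\mathcal C}_0$ be the free product of groups of order $2$ indexed by its vertices. Let ${\mathcal C}$ be the Coxeter group obtained by imposing $(rr')^5=1$ for all adjacent $r,r'$. Comparing presentations, we see that
$$M_0={\mathcal C}_0\rtimes S,\qquad M={\mathcal C}\rtimes S,$$
where the Coxeter generators are the elements $sq_0s\iv$ and $sq_3s\iv$.

We use three standard facts about Coxeter groups \cite[Chapters 3, 4]{Da}. They hold in infinite rank, since each involves finitely many generators.
\begin{itemize}
\item[(C1)] The product of two generators has the order prescribed by the presentation.
\item[(C2)] From a non-geodesic word one can delete two letters without changing its value.
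\item[(C3)] A left coset of $\la r,r'\ra$ has a unique shortest element $g$, and $|gx|=|g|+|x|$ for $x\in\la r,r'\ra$, where $|x|$ is the length in this dihedral group.
\end{itemize}

Let $\cT$ be the Cayley tree of ${\mathcal C}_0$. Let $\cX$ be the Cayley graph of ${\mathcal C}$ with a decagonal {\em face} attached to each coset of each subgroup $\la r,r'\ra$ with adjacent $r,r'$. Then $\cX$ is simply connected, and $\cT$ is the universal cover of its $1$-skeleton. The vertex sets are $M_0/S$ and $M/S$. So a word in the generators of $M_0$ traces a path in $\cT$ and in $\cX$, with one edge for each letter $q_0$ or $q_3$.

Deleting two letters from the Coxeter word of this path amounts to deleting two such letters from the original word. So by (C2), {\em a geodesic word of $M_0$ traces a geodesic in $\cT$, and a geodesic word of $M$ traces a geodesic in $\cX$.}

\begin{lemma}\label{nohub}
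Let $u$ be a word trivial in $M_0$. Assume that its path visits at most $30$ vertices of $\cT$ over each vertex of $\cX$. Then $u$ has area $O(|u|^2)$ in $M_0$.
\end{lemma}

\begin{proof}
Apply the halving argument with geodesic words $\hat v$. Their paths stay in the subtree traced by $u$. So we may assume that $u$ is a geodesic triangle of perimeter $n$.

The $q$-bands of a diagram for $u$ pair its $q$-letters by non-crossing chords. If the ends of a subword $yvy\iv$ are paired, then this subword equals $l_y(\pi(v))$, which is shorter. So every chord joins two different sides, and the chords form at most three parallel families. We build a new diagram with the same chords. Each chord is realized by a $q$-band whose history is the reduced word $\pi(v)$, of length at most $n$. These bands have $O(n^2)$ cells in total. The boundary words of the complementary regions are trivial in $B$ and have length $O(n)$. All but at most four of the regions lie between consecutive bands of a family.

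Fix a family. It joins a subword $y_1u_1y_2u_2\dots$ of one side to a subword $\dots v_2y_2\iv v_1y_1\iv$ of the next side. If $h_i$ is the history of the $i$-th band, then the boundary of the $i$-th region $\Gamma_i$ gives the equality
\begin{equation}\label{region}
r_{y_i}(h_i)=u_i\,l_{y_{i+1}}(h_{i+1})\,v_i
\end{equation}
in $B$. The first $500$ and the last $500$ regions of the family have total area $O(n^2)$. For any other region $\Gamma_j$ put
$$d=d_j=\sum_{|i-j|\le500}(1+|u_i|+|v_i|).$$
Then $d\le n$ and $\sum_jd_j=O(n)$. So it suffices to fill $\Gamma_j$ with $O(dn)$ cells.

This is clear if $|h_j|\le4d$, because then $\Gamma_j$ has perimeter $O(d)$. Otherwise write $h_j=a_jhb_j$ with $|a_j|=|b_j|=2d$. By (\ref{region}), $h_i=\pi(u_i)h_{i+1}\pi(v_i)$. Hence for $j-500\le i\le j+501$ we have reduced factorizations $h_i=a_ihb_i$, with $d\le|a_i|,|b_i|\le3d$, in which consecutive prefixes satisfy $a_i=\pi(u_i)a_{i+1}$.

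Let $|i-j|\le500$, and consider the $\theta$-bands of a diagram over $B$ for (\ref{region}) which start on the side $r_{y_i}(h_i)$. None returns to this side, since $h_i$ is reduced. Bands do not cross. So those ending on $u_i$ start among the first $d$ letters, and those ending on $v_i$ start among the last $d$ letters. Thus the bands starting on $h$ end on the side $l_{y_{i+1}}(h_{i+1})$. Under $\pi$, both ends of a band go to the same edge of the Cayley tree of $F$, and each of the two sides embeds in this tree. Therefore these bands join the two occurrences of $h$ letter by letter.

It follows that $r_{y_i}$ and $l_{y_{i+1}}$ take values in the same free factor of $B$, and that
$$g_i=r_{y_i}(a_i)\iv u_i\,l_{y_{i+1}}(a_{i+1})$$
lies in the tape group of this factor. If $y_{i+1}=y_i\iv$, then $g_i\ne1$, since otherwise $y_iu_iy_{i+1}$ could be shortened. So $y_ig_iy_{i+1}$ is a sector, and $h$ is applicable to it. We obtain a computation with $1001$ sectors and history $h$. Its initial contents have length $O(d)$ by the last formula, and so do its final contents, by symmetry. Apply Lemma \ref{width}.

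Suppose that (a) holds. Then the base $y_k\dots y_{k+1001}$, where $k=j-500$, is a subword of a power of $H$. Moreover, some history transforms this base, with trivial contents, into our initial admissible word. Hence
$$y_ku_k\dots u_{i-1}y_i=s\,y_k\dots y_i\,s_i\qquad(k\le i\le k+1001)$$
in $M_0$, with $s,s_i\in B$ and $s$ independent of $i$. So the path of $u$ in $\cT$ contains a translate of the path of the base. As $|H|=30$, the latter is a path without backtracking which goes more than $30$ times around one face of $\cX$. This contradicts the assumption.

So (b) holds. Cut $\Gamma_j$ along shortest words for the contents of its sector at the moments $0,d,2d,\dots$ and $|h|$. We get $O(n/d)$ loops in $B$, each of length $O(d)$. Their total area is $O(dn)$.
\end{proof}

The next lemma removes the hubs from a geodesic triangle. The count in its proof is a crude form of Strebel's classification of triangles \cite{St}.

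\begin{lemma}\label{triangle}
Let $\gamma$ be a product of three geodesic words of $M$ which is trivial in $M$, and let $n=|\gamma|$. Then one can insert in $\gamma$ words of the form $sH^{\pm1}s\iv$, of total length $O(n)$, so that the resulting word $\gamma^*$ is trivial in $M_0$ and has area $O(n^2)$ there.
\end{lemma}

\begin{proof}
The word $\gamma$ traces a geodesic triangle in $\cX$. Fill it by a diagram $\Delta$ over $\cX$ with the least number of faces. Two consecutive edges lie in at most one face of $\cX$, and $q_0$-edges alternate with $q_3$-edges along every face. So every interior vertex of $\Delta$ has even degree at least $4$.

Let $\Delta_0$ be a maximal subdiagram homeomorphic to a disc. Mark those of its boundary vertices which are corners of the triangle or at which the rest of $\Delta$ is attached. Every attached part contains a corner, since geodesics have no closed subpaths. So the number $j$ of marked vertices is at most $3$, they cut $\partial\Delta_0$ into geodesics, and $j=3$ for at most one $\Delta_0$.

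Suppose that $\Delta_0$ has more than one face. For a face $\Pi$, let $b(\Pi)$ be the number of its vertices of degree at least $3$ in $\Delta_0$. Assign the angle $\pi/2$ to the corners of faces at these vertices, and the angle $\pi$ to the others. No vertex has positive curvature, so the combinatorial Gauss--Bonnet formula gives
\begin{equation}\label{gb}
\sum_\Pi(4-b(\Pi))\ge4.
\end{equation}
Call $\Pi$ a {\em tip} if its edges on $\partial\Delta_0$ form exactly one arc and $b(\Pi)\le5$. This arc has length $11-b(\Pi)>5$. So it is not geodesic, and it has a marked inner vertex. Thus there are at most $j$ tips.

Define the {\em excess} of $\Pi$ as $b(\Pi)-2$ for a tip, and as $b(\Pi)-4$ otherwise. Every exterior arc of $\Pi$ contributes its two ends to $b(\Pi)$, and $b(\Pi)=10$ if there are no exterior arcs. Hence the excess is non-negative, and it is positive if $\Pi$ has an interior vertex. By (\ref{gb}), the total excess is at most $2j-4\le2$. So $b(\Pi)\le6$ for all $\Pi$. Moreover, at most two faces have interior vertices, and none has if $j<3$.

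Consequently $\Delta$ has at most $12$ interior vertices. Since $10>6+3$, every face $\Pi$ of $\Delta$ has an unmarked boundary vertex $v_\Pi$ of degree $2$. Its two edges come from a subword $(q_0sq_3)^{\pm1}$ of $\gamma$, where $s$ is a word in the generators of $S$. These edges lie in one face, so $s\in\lambda_1(F)p\lambda_3(F)$. Write $s=\lambda_1(a)p\lambda_3(b)$ as in Lemma \ref{near}, and insert $\lambda_1(a)H^{\pm1}\lambda_1(a)\iv$ between $q_0$ and $s^{\pm1}$. The inserted word traces the boundary of $\Pi$. We choose the sign so that it does so in the direction opposite to $\partial\Delta$. Different faces use disjoint subwords $s^{\pm1}$, so the insertions have total length $O(n)$.

Split every $v_\Pi$ into two vertices of degree $1$. This opens every face to the outside and turns the $1$-skeleton of $\Delta$ into a tree $\Delta'$. The path of $\gamma^*$ is the image of a closed path in $\Delta'$, so it lifts to a closed path in $\cT$. Hence $\gamma^*\in S$ in $M_0$. Since $S$ embeds in $M$, the word $\gamma^*$ is trivial in $M_0$.

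Each side of the triangle visits a vertex of $\cX$ at most once. So at most $2(3+12)=30$ vertices of $\Delta'$ lie over it, and Lemma \ref{nohub} applies to $\gamma^*$.
\end{proof}

\begin{lemma}\label{upper}
Let $g$ be a word of length $n$ trivial in $G$. At cost $O(n^2)$ it can be transformed into a word of length $O(n)$ which represents an element of $E$ in the group $A$.
\end{lemma}

\begin{proof}
We represent elements of $W$ by shortest words of $A$. By Lemma \ref{abels}, an equality in $A$ between words of length $O(n)$ costs $O(n^2)$. Note also that
\begin{equation}\label{ultra}
\ell(\omega+\omega')\le\max(\ell(\omega),\ell(\omega')),\qquad\ell(v\cdot\omega)\le\ell(\omega)+O(|v|).
\end{equation}

Let $\gamma$ be as in Lemma \ref{triangle}. Replace each inserted $H^{\pm1}$ in $\gamma^*$ by $w$. The resulting word equals $\omega\gamma$ in $A$, where $\omega\in W$ and $\ell(\omega)=O(1+|\gamma|)$ by (\ref{ultra}). So $\gamma=\omega$ in $G$ at cost $O(|\gamma|^2)$.

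For a word $v$ in the generators of $M$, let $\hat v$ be a geodesic word equal to it in $M$, with $\hat v=v$ for letters. We claim that if $|v|\le2^j$, then $v=\omega\hat v$ in $G$ at cost at most $C_24^j$, for some $\omega\in W$ with $\ell(\omega)\le C_12^j$. Indeed, divide $v$ into halves $v_1v_2$. By induction and the previous paragraph,
$$v=\omega_1\hat v_1\omega_2\hat v_2=(\omega_1+\hat v_1\cdot\omega_2)\,\hat v_1\hat v_2=(\omega_1+\hat v_1\cdot\omega_2+\omega_3)\,\hat v,$$
where $\ell(\omega_3)=O(2^j)$. By (\ref{ultra}), the new element has $\ell\le C_12^{j-1}+O(2^j)$, which is at most $C_12^j$ if $C_1$ is large. With $C_1$ fixed, the cost is $2C_24^{j-1}+O(4^j)$, which is at most $C_24^j$ if $C_2$ is large.

Now let $v$ be obtained from $g$ by deleting the $E$-letters. Then $v$ is trivial in $M$, so $v=\omega$ at cost $O(n^2)$, where $|\omega|_A=O(n)$. The word $gv\iv\omega$ is the required one.
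\end{proof}

\section{Lower bounds for areas of diagrams}

By (C3), every face of $\cX$ has a unique vertex closest to $1$. We say that the face {\em owns} its seven vertices which are at distance at least $2$ from that one.

\begin{lemma}\label{own}
Let non-negative numbers $a_\Pi$, almost all zero, be assigned to the faces of $\cX$, and non-negative numbers $b_v$ to its vertices. Assume that
$$b_v\ge a_\Pi-\sum_{\Pi'\ni v,\ \Pi'\ne\Pi}a_{\Pi'}\qquad\mbox{whenever }v\in\Pi.$$
Then $\sum b_v\ge4\sum a_\Pi$. In particular, $\cX$ has no non-zero finite $2$-cycles modulo $2$.
\end{lemma}

\begin{proof}
We first show that no vertex $v$ is owned by two faces. Suppose that $|vrr'|=|vss'|=|v|-2$, where $r,r'$ and $s,s'$ are pairs of adjacent generators. By (C3), if two distinct generators both shorten an element, then they are adjacent, and this element is the longest one in its coset of their subgroup.

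If $r=s$, then $r'$ and $s'$ both shorten $vr$. They are not adjacent because the graph is bipartite, so $r'=s'$. If $r\ne s$, then $r$ and $s$ are adjacent and $|vrs|=|vsr|=|v|-2$. The previous case gives $r'=s$ and $s'=r$. In both cases the two faces coincide.

Now add the inequalities for all pairs $(\Pi,v)$ in which $\Pi$ owns $v$. Each $a_\Pi$ is added seven times and subtracted at most three times. This proves the first assertion.

For the second, let $a$ be the indicator function of a finite non-empty set of faces. Let $b_v$ be $1$ if $v$ lies in exactly one of them, and $0$ otherwise. The first assertion shows that some vertex lies in exactly one of these faces, so they do not form a cycle.
\end{proof}

\begin{lemma}\label{lower}
Let $g$ be a word which represents an element $e\in E$ in the group $A$ and is trivial in $G$. Then $e=z_J$ for a finite set $J\subseteq L$. The area of $g$ in $G$ is at least $\varepsilon\sum_{m\in J}T(m)^2$, where $\varepsilon>0$ is a constant.
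\end{lemma}

\begin{proof}
{\bf Step 1.} All chains will be finite and taken modulo $2$. Let $Y$ be the Cayley complex of $M$ with the bigons $q_0^2$, $q_3^2$ collapsed to edges. We then identify those $q_0$-squares, $q_3$-squares and hub cells which have the same boundary. The hub cells correspond to the left cosets of the dihedral group $I_5=\la q_0,pq_3p\iv\ra$, which lies in the kernel of $\pi$.

There is a natural map $Y\to\cX$. Over a vertex $v$ lies a copy $Y_v$ of the Cayley complex of $S$. The squares over an edge form the product of this edge and the Cayley tree of $F$. Suppose that the hub cell $\mu I_5$ lies over a face $\Pi$. The hub cells over $\Pi$ are the cosets $\mu sI_5$, where $s\in S$ commutes with both generators of $I_5$. By (\ref{ret}), these are the cosets $\mu\lambda_1(h)I_5$, $h\in\Omega$.

Write $g$ freely as a product of $N$ conjugates of relators of $G$, where $N$ is its area. Deleting the $E$-letters turns $g$ and the relators of $A$ into freely trivial words. So we obtain a $2$-cycle $\zeta$ of $Y$ with at most $N$ cells.

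Next evaluate the same product in $E\rtimes M_0$. Only the conjugates of $(Hw)^{\pm1}$ survive. The conjugates of $H$ centralize $E$, and $W$ is central in $E$ and has exponent $2$. Therefore
\begin{equation}\label{value}
e=\sum\mu\cdot w,\qquad\mbox{the sum being over the hub cells $\mu I_5$ of $\zeta$.}
\end{equation}

{\bf Step 2.} By Lemma \ref{own}, $\zeta$ has an even number of hub cells over each face $\Pi$. Write them as $\mu_\Pi\lambda_1(h)I_5$, where $h$ runs over a set $\Omega_\Pi\subseteq\Omega$. Let $\eta_\Pi$ be the $1$-chain with boundary $\Omega_\Pi$ in the Cayley tree of $F$. It is the sum of the geodesics $[1,h]$, $h\in\Omega_\Pi$, so its edges map to the graph $\cR$.

Let $\cV_\Pi$ be the set of those $u\in\cV$ whose $\tau$-loop is covered by an odd number of edges of $\eta_\Pi$. Recall that $F$ fixes every $z_m$. So Lemma \ref{reach}, (\ref{move}) and (\ref{value}) give
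$$e=\sum_\Pi\ \sum_{u\in\cV_\Pi}z_{\nu(u)}.$$
Thus $e=z_J$ with $J\subseteq L$, and each $m\in J$ equals $\nu(u)$ for some $u$ in some $\cV_\Pi$. By Lemma \ref{eq}, it remains to prove that
\begin{equation}\label{goal}
\sum_\Pi\ \sum_{u\in\cV_\Pi}|u|^2=O(N).
\end{equation}

{\bf Step 3.} In the Cayley complex of $S$ consider the $1$-cycle $c_\Pi$ which is the sum of $\lambda_1(\eta_\Pi)$, of $p\lambda_3(\eta_\Pi)$, and of the paths labeled $p$ starting at $\lambda_1(h)$, $h\in\Omega_\Pi$. Let $a_\Pi$ be the least number of cells in a $2$-chain of this complex with boundary $c_\Pi$.

Let $\zeta_\Pi$ be the sum of the hub cells of $\zeta$ over $\Pi$ and of the squares along the copies of $\eta_\Pi$ which join these cells over the ten edges of $\Pi$. Then
$$\partial\zeta_\Pi=\sum_{x\in I_5}\mu_\Pi x\,c_\Pi .$$
This is one translate of $c_\Pi$ in $Y_v$ for each vertex $v$ of $\Pi$.

The chain $\zeta+\sum\zeta_\Pi$ has no hub cells, and its boundary has no $q_0$- or $q_3$-edges. Since a tree has no cycles, this chain has no squares over the edges of $\cX$ either. So it equals $\sum\zeta_v$, where $\zeta_v$ is the part of $\zeta$ in $Y_v$. Hence $\partial\zeta_v$ is the sum of the translates of $c_\Pi$ over all faces $\Pi\ni v$. By the triangle inequality for fillings, the numbers $b_v=|\zeta_v|$ satisfy the hypothesis of Lemma \ref{own}. Therefore $N\ge4\sum a_\Pi$.

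{\bf Step 4.} Take a chain of $a_\Pi$ cells bounding $c_\Pi$. Under $\pi$, a cell of the Cayley complex of $S$ maps to a vertex or to an edge of the Cayley tree of $F$. In the latter case it has exactly two $\theta$-edges.

Over an edge of $\eta_\Pi$ with an endpoint $h$, the cycle $c_\Pi$ has exactly two edges, incident to $\lambda_1(h)$ and to $p\lambda_3(h)$. So the filling chain contains a band joining them, all of whose cells lie over this edge. By (\ref{ret}), the length of the band is at least a positive constant times $|e_3(h)|$. Here $e_3(h)$ is the content of tape $3$ in the configuration reached by $h$.

Let $u\in\cV_\Pi$. An edge of $\eta_\Pi$ over the loop at $(1,c,u)$ lies on a geodesic in $\eta_\Pi$ which joins two points of $\Omega_\Pi$. This geodesic maps to a closed path of $\cR$ at $(1,1,1)$. By Lemma \ref{reach}, it covers every edge of the segment from $(u\iv,1,1)$ to $(1,c,u)$. Along this segment the content of tape $3$ takes the lengths $1,\dots,|u|$. The segments for different $u$ are disjoint. Hence $\sum_{u\in\cV_\Pi}|u|^2=O(a_\Pi)$, and (\ref{goal}) follows.
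\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

{\bf Proof of Theorem \ref{th2}.} Let $\delta$ be the Dehn function of $G$. By Lemma \ref{upper}, a trivial word of length $n$ can be transformed at cost $O(n^2)$ into a word of length $O(n)$ representing some $e\in E$. By Lemma \ref{lower}, $e=z_J$ with $J\subseteq L$. If $J$ is non-empty, then $\|z_J\|=2^{\max J}$, so $\max J=O(n)$ by Lemma \ref{abels}. Lemmas \ref{abels} and \ref{kill} now give
$$\delta(n)\le Cn^2+C\sum_{m\in L,\ m\le Cn}T(m)^2 .$$

Conversely, for $J=L\cap[1,n]$ the element $z_J$ has length $O(n)$ in $A$ and is trivial in $G$. So $\delta(Cn)\ge\varepsilon\sum_{m\in J}T(m)^2$ by Lemma \ref{lower}. Finally, $G$ retracts onto $D\cong{\mathbb Z}^4$, whence $n^2\preceq\delta$. \qed

\medskip

{\bf Proof of Theorem \ref{th1}.} Let $k(j)$ be the least integer with $4^{k(j)}\ge f(2^j)$. Then $k(j)\ge j$. Let the machine $\cN$ reject its input $m$ unless $m=2^j$ for some $j$. In that case it computes $k(j)$ and, if $j>0$, also $k(j-1)$. It rejects if these two numbers are equal. Otherwise it counts to $2^{k(j)}$ and accepts.

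By the hypothesis on $f$, we have $T(2^j)\asymp2^{k(j)}$ for the accepted inputs. Every value of $k$ is used exactly once, at its first appearance. Hence for $2^j\le n<2^{j+1}$,
$$\sum_{m\in L,\ m\le n}T(m)^2\asymp4^{k(j)}\asymp f(2^j).$$
Since $f$ is non-decreasing and $f(n)\ge n^2$, the Dehn function given by Theorem \ref{th2} is equivalent to $f$. \qed

\medskip

{\bf Proof of Corollary \ref{cy1}.} Testing the powers of $2$ up to $n$ finds the largest $n_i\le n$ in time $O(n)$. So the function in the corollary satisfies the hypotheses of Theorem \ref{th1}. Properties (1)--(3) follow from the definition of equivalence. \qed

\medskip

{\bf Proof of Corollary \ref{cy2}.} The word problem of $G$ is Turing equivalent to $L$. Indeed, a word for $z_m$ can be found effectively, and it is trivial in $G$ exactly when $m\in L$. Conversely, with an oracle for $L$ one computes the upper bound for $\delta$ obtained above, and this solves the word problem.

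Let $a_0,a_1,\dots$ be a recursive enumeration, without repetitions, of an infinite set of the given degree. Call $s'$ a {\em witness} for $s$ if $s'>s$ and $a_{s'}<a_s$. By Dekker's theorem \cite{De}, the set $Q$ of numbers having a witness has the same degree and has infinite complement. If $s\notin Q$, then every $r\in Q$ with $r<s$ has a witness $s'\le s$. Indeed, a witness $s'>s$ gives $a_s<a_{s'}<a_r$, so $s$ itself is a witness. Let $b(s)$ be a recursive bound for the time needed to search for the witnesses $s'\le s$ of any $r<s$.

Choose integers $m_s$ with
$$m_s\ge sb(s),\qquad m_{s+1}>(s+2)\max(m_s,g(m_s)),$$
so that in time $O(m)$ one can decide whether $m=m_s$ for some $s$, and find $s$. For example, let a machine compute these lower bounds one after another, waiting at each stage until its running time exceeds the current bound, and let $m_s$ be the moment when stage $s$ ends.

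Let $\cN$ accept only the numbers $m_s$ with $s\in Q$, as soon as it finds a witness. Then $L$ has the degree of $Q$. For $s\notin Q$,
$$\sum_{m\in L,\ m<m_{s+1}}T(m)^2=O\Bigl(\sum_{r<s}(m_r+b(s))^2\Bigr)=O(m_s^2).$$
By Theorem \ref{th2}, $\delta(x)=O(x^2)$ on the intervals $[m_s,g(m_s)]$ for all large $s\notin Q$. \qed

\end{document}
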